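\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Db}{\mathsf{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\Bord}{Bord}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\sVect}{sVect}
\DeclareMathOperator{\End}{End}
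\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}

\title{\large\textbf{Every TQFT of Dimension at Least Four Is Ordinary}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Theorems of Reutter, of Reutter and Schommer-Pries, and of Novey limit what a topological quantum field theory can detect, provided that certain algebras attached to the theory are semisimple. Novey calls a theory ordinary when all of these algebras are semisimple. We prove that the hypothesis always holds. In every dimension $n\geq4$, odd or even, each symmetric monoidal functor from the oriented smooth or topological bordism category to complex vector spaces is ordinary. We assume neither unitarity nor any extension to manifolds with corners. It follows that connected sum with a product of spheres is invertible in every such theory, that no such theory distinguishes $h$-cobordant manifolds of dimension at least $5$, and that the theorems above apply to all such theories. The proof attaches a finite supergroup to a TQFT, and uses punctured lens spaces to show that its odd part vanishes.
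\end{abstract}

\tableofcontents

\section{Introduction}

Manifolds are compact and oriented. They are smooth unless we say otherwise, and corners are rounded without comment. We write $\overline M$ for $M$ with the opposite orientation, and $\Db U=U\cup_\partial\overline U=\partial(U\times I)$ for the double of $U$.

\begin{definition}[\cite{atiyah}]
Let $\Bord_n$ be the category of closed $(n-1)$-manifolds and bordisms between them. A \textbf{TQFT of dimension $n$} is a symmetric monoidal functor $\Z:\Bord_n\to\Vect_\C$.
\end{definition}

Most results on the strength of TQFT invariants require the theory to be \emph{ordinary}, a semisimplicity condition recalled in Definition \ref{def:ord}. Such results leave open the possibility of stronger theories that violate the condition. Our main theorem says that there are none.

\begin{theoremalpha}[Theorem \ref{thm:ord}]\label{thm:A}
Every TQFT of dimension $n\geq4$ is ordinary. The same holds for TQFTs on the bordism category of topological manifolds.
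\end{theoremalpha}

\subsection{Ordinary TQFTs and Earlier Work}

Let $K$ be a closed $(n-q)$-manifold. The \textbf{reduction} of $\Z$ along $K$ is the $q$-dimensional TQFT $\Z(-\times K)$. The product of $K$ with a $q$-disk with two holes makes $\Z(S^{q-1}\times K)$ a Frobenius algebra, which is commutative for $q\geq2$.

\begin{definition}[\cite{novey}]\label{def:ord}
The theory $\Z$ is \textbf{ordinary} if the algebra $\Z(S^{q-1}\times K)$ is semisimple for all $1\leq q\leq n$ and all $K$. It is \textbf{simple} if $\Z(S^{n-1})\cong\C$.
\end{definition}

Sawin \cite{sawin} showed that a TQFT splits into indecomposable summands, one for each local factor of the \emph{sphere algebra} $\Z(S^{n-1})$. He called an indecomposable theory \emph{nilpotent} if it is not simple, and he classified the nilpotent theories of dimension $2$, of which there are many.

Reutter \cite{reutter} proved that a semisimple $4$-dimensional TQFT is a stable diffeomorphism invariant, so it cannot detect exotic smooth structures on oriented manifolds. He also proved that unitary theories and once-extended theories are semisimple, which recovers a theorem of Freedman, Kitaev, Nayak, Slingerland, Walker and Wang \cite{fknsww}. Reutter and Schommer-Pries \cite{rsp} extended stable diffeomorphism invariance to all even dimensions. Novey \cite{novey} then found pairs of closed manifolds, in every dimension $\geq5$, that are not homotopy equivalent and that no ordinary TQFT distinguishes. Her pairs are simply connected in dimensions $\geq6$. These authors point out that all known theories of dimension at least $4$ satisfy their hypotheses. This raises the following question.

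\begin{question}\label{q:main}
Is there a nilpotent TQFT, or any other non-ordinary TQFT, of dimension at least $4$?
\end{question}

Much less is known about arbitrary theories. Gripaios and Randal-Williams \cite{grw} showed, with no semisimplicity hypothesis, that TQFTs do not detect the Milnor sphere. Their proof uses residual finiteness of linear groups and does not bear on the algebras above. Theorem \ref{thm:A} answers Question \ref{q:main} in the negative, by an argument that does not depend on the parity of $n$.

\subsection{Summary of Results and Plan of the Paper}

Section \ref{sec:growth} records that the dimensions of the state spaces of $\Z$ are the values of another TQFT. In particular, they grow at most exponentially under connected sum.

In Section \ref{sec:fiber} we feed this bound into Deligne's theorem on tensor categories. The result is a functor $\Phi$ to super vector spaces that turns connected sums into tensor products. Tannakian reconstruction has been applied to unitary field theories, with disjoint union as the tensor product, by McNamara and Wang \cite{mw}. The step from growth to semisimplicity is an argument of Etingof and Penneys \cite{ep}.

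In Section \ref{sec:group} we show that $\Phi(S^1\times S^{n-2})$ is the algebra of functions on a finite supergroup. This is a higher-dimensional form of the observation of Crane and Yetter \cite{cy} and Kerler \cite{kerler} that the punctured torus is a Hopf algebra. An indecomposable theory is simple exactly when the supergroup has no odd part.

Section \ref{sec:sphere} rules out the odd part. We split $S^n$ along the boundary $Y_p$ of a thickened punctured lens space. If the odd part is nonzero, the two sides give independent states for almost all primes $p$. The state spaces of the manifolds $\#^rY_p$ then grow exponentially in $r$, whereas the dimension formula shows that they are bounded. Section \ref{sec:four} supplies an additional step for $n=4$.

\begin{theoremalpha}[Theorem \ref{thm:sphere}]
Every TQFT of dimension $n\geq4$ is a finite direct sum of simple TQFTs.
\end{theoremalpha}

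In Section \ref{sec:ord} we show that simple theories are ordinary, by an induction over handles. This completes the proof of Theorem \ref{thm:A}. Section \ref{sec:cons} draws the consequences for manifold invariants.

\begin{theoremalpha}[Theorem \ref{thm:stable}, Corollary \ref{cor:pairs}]
No TQFT of dimension $n\geq4$ distinguishes two connected manifolds that become diffeomorphic after connected sum with the same products of spheres $S^j\times S^{n-j}$. No TQFT distinguishes $h$-cobordant closed manifolds of dimension $\geq5$, or orientation-preserving homeomorphic closed $4$-manifolds, or the two members of any of Novey's pairs.
\end{theoremalpha}

\begin{remark}
The target category matters to the proof. For super vector spaces, the dimension formula of Lemma \ref{lem:growth} computes only a superdimension, and in characteristic $p$ it computes only a residue modulo $p$. We claim nothing for those targets, or in dimension $3$.
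\end{remark}

\section{Local Operators and the Size of State Spaces}\label{sec:growth}

Let $\Z$ be a TQFT of dimension $n\geq2$. Let $A=\Z(S^{n-1})$, and let $\eps:A\to\C$ be the Frobenius trace, given by the disk. A closed connected $n$-manifold $M$ with an open disk removed defines an element $[M]\in A$, and
\[
[M\#N]=[M][N],\qquad \Z(M)=\eps([M]).
\]

By \cite[Theorem 1]{sawin}, the splitting of $A$ into local algebras comes from a splitting $\Z=\bigoplus_i\Z_i$. Here $\Z(Y)=\bigoplus_i\Z_i(Y)$ for connected $Y$, and connected bordisms act diagonally. We call $\Z$ \textbf{indecomposable} if $A$ is local. In that case let $\chi:A\to\C$ be the residue map, and put
\[
f(M)=\chi([M]).
\]
Then $f(S^n)=1$ and $f(M\#N)=f(M)f(N)$. If $\Z$ is simple, then $\Z(S^n)\neq0$, and $\Z(W\#M)=f(M)\Z(W)$ for every nonempty bordism $W$.

\begin{lemma}[{cf.\ \cite[Section 4]{sawin}}]\label{lem:handle}
Let $\Z$ be indecomposable, and let $h=[S^1\times S^{n-1}]$. If $\Z$ is simple, then $h\neq0$. Otherwise $h^2=0$.
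\end{lemma}

\begin{proof}
Cutting $S^1\times S^{n-1}$ along a sphere shows that $\eps(ha)$ is the trace of multiplication by $a$ on $A$. Thus $\eps(h)=\dim A\neq0$. If $a$ lies in the maximal ideal $\mathfrak m$, then $\eps(hab)=0$ for all $b$, so $ha=0$. If $\mathfrak m\neq0$, it follows that $h$ is not a unit. Then $h\in\mathfrak m$, and $h^2=0$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $n\geq3$, and let $\W$ be the reduction of $\Z$ along $S^1$. For closed connected $(n-1)$-manifolds $Y_1,\dots,Y_r$,
\[
\dim\Z(Y_1\#\cdots\#Y_r)=\eps\big([Y_1]\cdots[Y_r]\big),
\]
where the right side is computed in the sphere algebra of $\W$. If the $Y_i$ come from a fixed finite list, this number is at most $C^r$ for a constant $C$.
\end{lemma}

\begin{proof}
We have $\dim\Z(Y)=\Z(Y\times S^1)=\W(Y)$. For the bound, choose a submultiplicative norm on the sphere algebra of $\W$.
\end{proof}

\section{A Fiber Functor for Connected Sums}\label{sec:fiber}

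From now on $n\geq4$.

\subsection{Based Bordisms}

\begin{definition}
The objects of the \textbf{based bordism category} $\B_n$ are closed connected $(n-1)$-manifolds with an oriented embedding of $D^{n-1}$, the \emph{base disk}. A morphism is a diffeomorphism class of connected bordisms with an embedded tube $D^{n-1}\times I$ joining the base disks.
\end{definition}

To tensor two objects, remove their base disks and glue the results into two round holes in $D^{n-1}$. Then cap off the outer boundary with a new base disk. Morphisms are tensored in the same way along their tubes. Thus $Y\otimes Y'=Y\#Y'$, and the unit $\mathbf 1$ is $S^{n-1}$. This is an action of the operad of little $(n-1)$-disks. Its spaces are simply connected because $n-1\geq3$, so $\B_n$ is symmetric monoidal.

A morphism $\mathbf 1\to Y$ is the same as a connected manifold with boundary $Y$, and similarly for morphisms $Y\to\mathbf 1$. If $Y^\circ$ is $Y$ minus its open base disk, then $Y^\circ\times I$ has boundary $Y\#\overline Y$. It serves as evaluation and coevaluation, so $\overline Y$ is dual to $Y$ and $\B_n$ is rigid.

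Forgetting disks and tubes gives a functor $\B_n\to\Bord_n$. It is lax symmetric monoidal, by means of the disk $D^n$ and the $1$-handle bordisms from $Y\sqcup Y'$ to $Y\#Y'$. We may therefore regard a TQFT as a lax symmetric monoidal functor on $\B_n$.

Most of our morphisms come from embeddings. Call a connected $n$-manifold $U$ \emph{based} if $\partial U$ is connected and has a base disk. Let $U\to U'$ be an oriented embedding that matches the base disks. Add a collar to $U'$ and remove the interior of $U$. The result is a morphism $\partial U\to\partial U'$, whose tube runs through the collar. We call it the \textbf{complement} of the embedding. It depends only on the based isotopy class of the embedding. Taking complements respects composition, and turns boundary connected sum $\natural$ into $\otimes$.

\subsection{The Functor $\Phi$}

We use the following form of Deligne's theorem.

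\begin{theorem}[{\cite[0.5, 0.6]{deligne}}]\label{thm:deligne}
Let $\mathcal T$ be a rigid abelian $\C$-linear symmetric monoidal category with $\End(\mathbf 1)=\C$, generated as a tensor category by finitely many objects. Suppose that, for each object $X$, the length of $X^{\otimes r}$ is bounded by an exponential function of $r$. Then there is a $\C$-linear symmetric monoidal functor from $\mathcal T$ to the category $\sVect_\C$ of finite-dimensional super vector spaces.
\end{theorem}

Each of our applications of the next proposition involves only finitely many objects of $\B_n$, their duals, and tensor products of these. To meet the finiteness condition in Theorem \ref{thm:deligne}, we let $\B$ be the full subcategory of $\B_n$ on such a collection. It is always understood to contain the objects under discussion.

\begin{proposition}\label{prop:phi}
Let $\Z$ be indecomposable. There are a symmetric monoidal functor $\Phi:\B\to\sVect_\C$ and a monoidal natural transformation $\kappa:\Z\to\Phi$ whose value on $S^{n-1}$ is $\chi$. In particular, $\Phi$ sends a closed connected $n$-manifold $M$ to the scalar $f(M)$.
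\end{proposition}

\begin{proof}
The rigid category $\B$ is enriched in itself, and we change the enrichment along the lax symmetric monoidal functor $\Z$. This gives a $\C$-linear rigid symmetric monoidal category $\mathcal C$ with the same objects and with
\[
\Hom_{\mathcal C}(X,Y)=\Z(Y\#\overline X).
\]
It receives a symmetric monoidal functor from $\B$. We have $\Hom_{\mathcal C}(\mathbf 1,Y)=\Z(Y)$ and $\End_{\mathcal C}(\mathbf 1)=A$.

Adjoin finite direct sums to $\mathcal C$. The morphisms $u$ with $\chi(\tr(vu))=0$ for all $v$ form a tensor ideal. Let $\mathcal C'$ be the quotient. In $\mathcal C'$ we have $\End(\mathbf 1)=\C$, and the trace form on each algebra $\End(X)$ is nondegenerate. By Lemma \ref{lem:growth}, $\dim\End(X^{\otimes r})$ grows at most exponentially in $r$.

We claim that each $\End(X)$ is semisimple; compare \cite{ep}. If not, the last nonzero power of its radical is an ideal of square zero. The trace cannot vanish on this ideal, so there is a $u$ with $u^2=0$ and $\tr u\neq0$. For a permutation $\sigma\in S_r$, the number $\tr(\sigma\circ u^{\otimes r})$ is the product of the numbers $\tr(u^\ell)$, where $\ell$ runs over the cycle lengths of $\sigma$. It is nonzero exactly when $\sigma=1$. So the matrix with entries $\tr(\sigma^{-1}\tau\circ u^{\otimes r})$ is invertible, and the $r!$ permutations are linearly independent in $\End(X^{\otimes r})$. This contradicts the growth bound.

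Hence the idempotent completion $\mathcal T$ of $\mathcal C'$ is a semisimple abelian category \cite[Lemma 2]{jannsen}. The length of $X^{\otimes r}$ is at most $\dim\End(X^{\otimes r})$, so Theorem \ref{thm:deligne} applies. Let $\Phi$ be the composite $\B\to\mathcal C\to\mathcal T\to\sVect_\C$, and let $\kappa$ be the induced map $\Hom_{\mathcal C}(\mathbf 1,Y)\to\Phi(Y)$.
\end{proof}

Although $\Z$ takes values in vector spaces, nothing so far prevents $\Phi(Y)$ from having an odd part.

\section{The Finite Supergroup of a TQFT}\label{sec:group}

Let $\Z$ be indecomposable. Let $H_r=\natural^r(S^1\times D^{n-1})$, with the spin structure induced by its standard embedding in $S^n$. Since $n\geq4$, homotopic embedded arcs are isotopic, and the two framings of an arc are told apart by a spin structure. So each homomorphism $\pi_1H_r\to\pi_1H_s$ is induced by a spin-preserving based embedding, which is unique up to based isotopy. Taking complements gives a symmetric monoidal functor from finitely generated free groups, under free product, to $\B_n$.

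It follows that
\[
F=\Phi(\partial H_1)=\Phi(S^1\times S^{n-2})
\]
is a commutative Hopf algebra in $\sVect_\C$. The product comes from the folding map $\langle x,y\rangle\to\langle x\rangle$. The coproduct $\Delta$ comes from $x\mapsto xy$, and the counit $c$ comes from $x\mapsto1$.

By Kostant's theorem \cite[Theorem 3.3]{kostant}, a finite-dimensional commutative Hopf superalgebra over $\C$ is the algebra of functions on a supergroup $\g\rtimes\Gamma$. Here $\Gamma$ is a finite group and $\g$ is a purely odd vector group. So
\[
F\cong\Lambda(\g^*)\otimes\C^\Gamma
\]
as algebras. Put $m=\dim\g$.

For odd $p$, let $X_p^n$ be the result of surgery on a loop of degree $p$ in $S^1\times S^{n-1}$. The framing does not matter, because the twist along $\mathrm{pt}\times S^{n-1}$ exchanges the two framings.

\begin{proposition}\label{prop:group}
\begin{enumerate}
\item For every odd prime $p$ not dividing $|\Gamma|$, we have $f(X^n_p)=p^m$.
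\item The theory $\Z$ is simple if and only if $m=0$. In that case $f(S^2\times S^{n-2})\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $S^n=H_1\cup Q$, with $Q=D^2\times S^{n-2}$. The counit $c$ is the cap $Q$. Let $\lambda:F\to\C$ be given by the cap $\overline{H_1}$, and let $\delta\in F$ be given by the filling $\overline Q$. Then
\[
\lambda(\delta)=f(S^n)=1,\qquad\lambda(1)=f(S^1\times S^{n-1}),\qquad c(\delta)=f(S^2\times S^{n-2}).
\]
We first show that, for all $a\in F$,
\begin{equation}\label{eq:integrals}
a\delta=c(a)\delta,\qquad(\id\otimes\lambda)\Delta(a)=\lambda(a)1.
\end{equation}

The map $a\mapsto a\delta$ is the complement of a spin-preserving embedding $H_1\to\overline Q$. Since $Q$ is simply connected, this embedding is isotopic to the standard one inside a disk. The complement of the latter is $a\mapsto c(a)\delta$.

The two sides of the second identity are complements of embeddings of $H_1$ in $H_1\#(S^1\times S^{n-1})$. These embeddings follow the loops $xy$ and $y$, where $x$ and $y$ generate the fundamental groups of the two summands. View the second summand as a $0$-surgery on $H_1$, and drag one of its feet around $x$. This gives a diffeomorphism, fixed near the boundary, that takes $y$ to $xy$. A twist along $\mathrm{pt}\times S^{n-1}$ corrects the framing if necessary. This proves \eqref{eq:integrals}.

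(1) By \eqref{eq:integrals}, the nonzero element $\delta$ annihilates $\ker c$. It is therefore supported on the identity component $\g$, where it spans $\Lambda^m(\g^*)$. Let $\psi:F\to F$ come from $x\mapsto x^p$. This is pullback along the $p$th power map of $\g\rtimes\Gamma$. Since $p$ does not divide $|\Gamma|$, only the identity component is mapped into the identity component, and there the map is multiplication by $p$. Hence $\psi(\delta)=p^m\delta$. The closed manifold that computes $\lambda(\psi(\delta))$ is $X^n_p$, so $f(X_p^n)=p^m$.

(2) By \eqref{eq:integrals}, $\lambda$ is invariant under left translation. Suppose that $m>0$, and let $v_1,\dots,v_m$ be linear coordinates on $\g$. Then $\lambda$ kills the image of $\partial/\partial v_1$, so $\lambda(1)=\lambda(\partial v_1/\partial v_1)=0$. Suppose instead that $m=0$. Then $\lambda$ is a nonzero multiple of summation over $\Gamma$, and $\delta$ is a nonzero multiple of the indicator function of the identity. So $\lambda(1)\neq0$ and $c(\delta)\neq0$. By Lemma \ref{lem:handle}, $\Z$ is simple exactly when $\lambda(1)\neq0$.
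\end{proof}

\section{Semisimplicity of the Sphere Algebra}\label{sec:sphere}

Let $p$ be an odd prime, and let $L_p^\circ$ be the lens space $L(p,1)$ minus an open disk. By Zeeman's theorem \cite{zeeman}, the $2$-twist spin of the $(2,p)$ torus knot is a fibered knot in $S^4$ with fiber $L_p^\circ$. Thus $S^4$ is a union of two copies of $L_p^\circ\times I$. Thickening one of them gives, for each $n\geq4$, a splitting
\[
S^n=V_p\cup_{Y_p}V_p',\qquad V_p=L_p^\circ\times D^{n-3},\qquad Y_p=\partial V_p.
\]
All three pieces are connected. The manifold $V_p$ consists of a $0$-handle, a $1$-handle, and a $2$-handle attached with degree $p$. Hence
\begin{equation}\label{eq:pieces}
\Db V_p\cong X^n_p,\qquad
Y_p\cong\begin{cases}X_p^{n-1}&\text{if }n\geq5,\\ L(p,1)\#\overline{L(p,1)}&\text{if }n=4.\end{cases}
\end{equation}

\begin{lemma}\label{lem:ring}
Let $\Z$ be indecomposable. There is a finitely generated subring of $\C$ that contains $f(\Db V'_p)$ for every odd prime $p$.
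\end{lemma}

\begin{proof}
If $n=4$, then $\Db V_p'\cong\Db V_p$. By Proposition \ref{prop:group}, all but finitely many of the numbers in question are integers.

Let $n\geq5$. The $0$- and $1$-handle of $V_p$ form a neighborhood of an unknotted circle in $S^n$, with complement $Q=D^2\times S^{n-2}$. The core of the $2$-handle is a proper disk in $Q$ that represents $\pm p\in H_2(Q,\partial Q)$. Removing a neighborhood of this disk from $Q$ leaves $V'_p$. So $\Db V_p'$ is obtained from $\Db Q=S^2\times S^{n-2}$ by surgery on the doubled disk, which is a $2$-sphere of degree $\pm p$. Homotopic embeddings of $S^2$ in a simply connected manifold of dimension $\geq5$ are isotopic \cite{haefliger}, and $\pi_2\mathrm{SO}(n-2)=0$. Therefore surgery on any $2$-sphere of degree $p$ yields $\Db V'_p$.

Let $U=\natural^2(S^2\times D^{n-2})$, with core spheres $x$ and $y$. A handle slide gives a diffeomorphism $\varphi$ of $U$ that acts on homology by $x\mapsto x$ and $y\mapsto y+x$. Embed $U$ in $S^2\times S^{n-2}$ so that $x$ has degree $1$ and $y$ has degree $0$. Let $R$ be the complement of $U$ and of a further small disk, and let $U_y$ be the result of surgery on $y\subset U$. Gluing $U_y$ to $R$ by $\varphi^p$ performs surgery on a sphere of degree $p$. Thus
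\[
[\Db V'_p]=\Z(R)\circ\Z(\varphi|_{\partial U})^p\circ\Z(U_y).
\]
So $f(\Db V_p')$ lies in the ring generated by the matrix entries of $\chi\circ\Z(R)$, $\Z(\varphi|_{\partial U})$ and $\Z(U_y)$ in fixed bases.
\end{proof}

\begin{lemma}\label{lem:bounded}
For any $\Z$, there are infinitely many primes $p$ for which
\[
\dim\Z\big((\#^rY_p)\#\partial H_2\big)
\]
is independent of $r$.
\end{lemma}

\begin{proof}
Let $\W=\bigoplus_i\W_i$ be the reduction of $\Z$ along $S^1$, split into indecomposable summands. Let $y_i=[Y_p]$ and $h_i=[S^1\times S^{n-2}]$, computed in the sphere algebra of $\W_i$. By Lemma \ref{lem:growth}, the dimension in question is
\[
\sum_i\eps_i\big(y_i^rh_i^2\big).
\]
By Lemma \ref{lem:handle}, only the simple summands contribute. It is enough to find infinitely many $p$ such that $y_i=1$ for all of these.

If $n\geq5$, the theories $\W_i$ have dimension at least $4$, so Proposition \ref{prop:group} applies to them. A simple summand has $m=0$. By \eqref{eq:pieces}, it therefore has $y_i=1$ for all large $p$.

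If $n=4$, Proposition \ref{prop:lens} below gives an integer $N\geq1$ such that $y_i=1$ whenever $p\equiv1\pmod N$. There are infinitely many such primes.
\end{proof}

\begin{theorem}\label{thm:sphere}
Every indecomposable TQFT of dimension $n\geq4$ is simple. Equivalently, the sphere algebra of every TQFT of dimension $n\geq4$ is semisimple.
\end{theorem}

\begin{proof}
Let $\Z$ be indecomposable, and let $p$ be one of the primes of Lemma \ref{lem:bounded} that does not divide $|\Gamma|$. The manifold $Y_p$ has two fillings, $U_0=V_p$ and $U_1=\overline{V'_p}$. By \eqref{eq:pieces} and Proposition \ref{prop:group}, the matrix of the numbers $f(U_\alpha\cup\overline{U_\beta})$ is
\[
G=\begin{pmatrix}p^m&1\\1&f(\Db V'_p)\end{pmatrix}.
\]

The $2^r$ manifolds $U_{\alpha_1}\bs\cdots\bs U_{\alpha_r}\bs H_2$ define vectors in $\Z((\#^rY_p)\#\partial H_2)$. The $2^r$ manifolds $\overline{U_{\beta_1}}\bs\cdots\bs\overline{U_{\beta_r}}\bs Q\bs Q$ define linear functionals on this space: remove a disk to obtain a map to $A$, and then apply $\chi$. Since $H_1\cup Q=S^n$ and $f$ is multiplicative, the matrix of pairings is $G^{\otimes r}$.

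If $G$ were invertible, the state space would have dimension at least $2^r$ for every $r$. This contradicts Lemma \ref{lem:bounded}. Hence
\[
p^m\,f(\Db V'_p)=1
\]
for infinitely many primes $p$. If $m>0$, all of these primes are invertible in the ring of Lemma \ref{lem:ring}. But only finitely many primes are invertible in a finitely generated subring of $\C$. So $m=0$, and $\Z$ is simple by Proposition \ref{prop:group}.
\end{proof}

\section{The Additional Step in Dimension 4}\label{sec:four}

When $n=4$, the reduced theory in Lemma \ref{lem:bounded} has dimension $3$, and Proposition \ref{prop:group} does not apply to it. We evaluate it on lens spaces directly. This section relies only on Section \ref{sec:growth}. The first lemma is a geometric version of the argument from \cite{ep} that appeared in Proposition \ref{prop:phi}.

\begin{lemma}\label{lem:torus}
If $\W$ is a simple $3$-dimensional TQFT, then the algebra $\W(S^1\times S^1)$ is semisimple.
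\end{lemma}

\begin{proof}
Suppose a closed $3$-manifold contains disjoint framed knots, each labeled by an element of $\W(S^1\times S^1)$. Evaluating the exterior of the knots on the labels gives a number. Two parallel knots labeled $a$ and $b$ may be replaced by one labeled $ab$. The Frobenius trace $\eps(a)$ is the value of $S^2\times S^1$ with $\mathrm{pt}\times S^1$ labeled $a$, for any framing.

If the algebra is not semisimple, it has a nonzero ideal of square zero, on which $\eps$ cannot vanish. Choose $a$ with $a^2=0$ and $\eps(a)\neq0$.

Let $T$ be a once-punctured torus, and let $\gamma\subset T$ be a nonseparating curve. Given a braid $\beta$ on $r$ strands, take its closure in $S^3$ with the blackboard framing. Replace the tubular neighborhood $D^2\times S^1$ of each component by $T\times S^1$. Over one point $t$ of each of the $r$ strands, label the curve $\gamma\times\{t\}$ by $a$, with the framing given by $T$. Let $w(\beta)$ be the resulting number.

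If the permutation of $\beta$ is nontrivial, two labeled curves are parallel, so $w(\beta)=0$. If $\beta$ is the trivial braid, the manifold is a connected sum of $r$ copies of $\Db(T\times I)\cong\#^2(S^2\times S^1)$. In each copy, $\gamma$ is the circle $\mathrm{pt}\times S^1$ of one summand. Since $\W$ is simple, Lemma \ref{lem:handle} and $\eps(a)\neq0$ give $w(\beta)\neq0$.

Choose a braid $\beta_\sigma$ over each $\sigma\in S_r$. The matrix with entries $w(\beta_\sigma^{-1}\beta_\tau)$ is diagonal and invertible. A sphere around $\beta_\tau$ meets the closed braid in $2r$ points, so it becomes a separating surface $\Sigma_{2r}$ of genus $2r$. One side depends only on $\sigma$, and the other only on $\tau$. Thus $\dim\W(\Sigma_{2r})\geq r!$ for all $r$, which contradicts Lemma \ref{lem:growth}.
\end{proof}

\begin{proposition}\label{prop:lens}
Let $\Z$ be a $4$-dimensional TQFT. There is an integer $N\geq1$ with the following property. In every simple summand $\W$ of the reduction of $\Z$ along $S^1$,
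\[
[L(p,1)]=[\overline{L(p,1)}]=1\qquad\text{whenever }p\equiv1\pmod N.
\]
\end{proposition}

\begin{proof}
The product on $\W(S^1\times S^1)$ is given by $(\text{pair of pants})\times S^1$. Let $t$ be the operator induced by the Dehn twist along $\mathrm{pt}\times S^1$. Twisting along a vertical annulus that joins an input to the output shows that $t(ab)=t(a)b$. So $t$ is multiplication by $t(1)$, and it is diagonalizable by Lemma \ref{lem:torus}.

The space $\W(S^1\times S^1)$ is a summand of $\Z(T^3)$, and $t$ is the restriction of the action of an elementary matrix $e\in\SL_3(\mathbb Z)$. The matrix $e$ is the commutator of two matrices that commute with it. These preserve each generalized eigenspace of $e$ on $\Z(T^3)$, so $e$ has determinant $1$ there. Hence the eigenvalues of $t$ are roots of unity, and $t^N=1$ for some $N$. We choose one $N$ for all the simple summands.

Gluing two copies of $D^2\times S^1$ by the $k$th power of the twist gives $L(p,1)$ and its mirror image for $k=\pm p$, and gives $S^3$ for $k=\pm1$. If $p\equiv1\pmod N$, then $\W$ therefore takes the value $\W(S^3)$ on both lens spaces. Since $\W$ is simple, this is the claim.
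\end{proof}

\section{Simple TQFTs Are Ordinary}\label{sec:ord}

Until Theorem \ref{thm:ord}, $\Z$ is a simple TQFT of dimension $n\geq4$. For $1\leq j\leq n-1$, put $s_j=f(S^j\times S^{n-j})$.

\begin{lemma}\label{lem:sj}
Every $s_j$ is nonzero.
\end{lemma}

\begin{proof}
Lemma \ref{lem:handle} and Proposition \ref{prop:group} give $s_1\neq0$ and $s_2\neq0$. Let $1\leq j\leq n-4$. The reduction of $\Z$ along $S^j$ has dimension at least $4$. By Theorem \ref{thm:sphere}, its sphere algebra $\Z(S^{n-j-1}\times S^j)$ has no nonzero nilpotent elements.

Let $\omega$ be the element given by $S^{n-j-1}\times D^{j+1}$. It is nonzero, because its trace is $\Z(S^n)$. The element $\omega^2$ is given by $S^{n-j-1}\times D^{j+1}$ surgered along a standardly framed sphere $\mathrm{pt}\times S^j$. This surgery is a connected sum with $S^{j+1}\times S^{n-j-1}$. So $\omega^2=s_{j+1}\omega$, and $s_{j+1}\neq0$. The symmetry $s_j=s_{n-j}$ covers the remaining cases.
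\end{proof}

\subsection{The Algebra of a Double}

Let $P$ be a connected $(n-1)$-manifold with a chosen $(n-2)$-disk $b\subset\partial P$. Then $P\times I$ is based, with boundary $\Db P$ and base disk $b\times I$. Stacking in the $I$ direction gives a based embedding
\[
(P\times I)\bs(P\times I)\to P\times I.
\]
Its complement $\mu$ makes $\Db P$ an algebra in $\B_n$, with unit $P\times I$. We obtain algebras $\Z(\Db P)$ and
\[
E(P)=\Phi(\Db P),
\]
and $\kappa:\Z(\Db P)\to E(P)$ is a homomorphism. Let $\eps_P:E(P)\to\C$ be given by the cap $\overline{P\times I}$. When we speak of the radical or the semisimplicity of $E(P)$, we mean those of the underlying ungraded algebra.

\begin{lemma}\label{lem:E}
\begin{enumerate}
\item A based embedding $P\to P'$ induces algebra homomorphisms $\Z(\Db P)\to\Z(\Db P')$ and $E(P)\to E(P')$. A based diffeomorphism carries $\eps_P$ to $\eps_{P'}$.
\item We have $E(P\bs P')=E(P)\otimes E(P')$ as superalgebras, and $\eps_{P\natural P'}=\eps_P\otimes\eps_{P'}$.
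\item The form $(a,a')\mapsto\eps_P(aa')$ on $E(P)$ is nondegenerate.
\item If $a$ is in the image of $\kappa$, then $\eps_P(aa')=\eps_P(a'a)$ for all $a'\in E(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The product of an embedding with $I$ commutes with stacking, and the product of a diffeomorphism with $I$ extends over the cap.

(2) Inside $(P\bs P')\times I$, layers of $P$ and layers of $P'$ can be moved past one another in the $I$ direction. So the images of $E(P)$ and $E(P')$ commute in the graded sense, and multiplying them gives the isomorphism $\Phi(\Db P)\otimes\Phi(\Db P')\to\Phi(\Db P\#\Db P')$. The cap for $P\bs P'$ is the boundary connected sum of the two caps.

(3) The manifold $\Db(P\times I)$ is an open book with page $P$ and trivial monodromy. Removing two thickened pages, pushed off the binding, leaves a cylinder $\Db P\times I$. The morphism $\eps_P\circ\mu$ is this cylinder with a vertical tube removed. Its mate $\Db P\to\overline{\Db P}$ under duality is therefore a cylinder with a vertical tube, which is an isomorphism in $\B_n$.

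(4) A half turn of the open book exchanges the two pages. So the mates of $\eps_P\circ\mu$ and of its composite with the symmetry become the same bordism when their tubes are forgotten. They induce the same map on $\Z(\Db P)$. By naturality of $\kappa$, they agree on the image of $\kappa$. No sign appears, since this image is even.
\end{proof}

For $1\leq j\leq n-2$, let $T_j=S^j\times D^{n-1-j}$. Note that $\eps_{T_j}(1)=s_j$. The next computation is related to the use of window elements in \cite{reutter,rsp}.

\begin{lemma}\label{lem:Tj}
The algebra $E(T_j)$ is semisimple.
\end{lemma}

\begin{proof}
Write $T_j$ as the union of a $0$-handle $h^0$, which contains $b$, and a $j$-handle $h^j$. We may take the image of the stacking embedding to be
\[
\big(T_j\times[0,\tfrac13]\big)\cup\big(h^0\times I\big)\cup\big(T_j\times[\tfrac23,1]\big).
\]
What remains is the slab $h^j\times[\frac13,\frac23]$, which is a $(j+1)$-handle. So $\mu$ is the trace of attaching this slab. Let $\mu^\dagger$ be the reversed bordism, which removes it.

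In a stack of three layers the two slabs are disjoint, so attaching one commutes with removing the other. This gives
\[
(\mu\otimes\id)(\id\otimes\mu^\dagger)=\mu^\dagger\mu=(\id\otimes\mu)(\mu^\dagger\otimes\id).
\]
Thus $\Phi(\mu^\dagger)$ is a map of bimodules.

The composite $\mu\mu^\dagger$ is the cylinder on $\Db T_j=S^j\times S^{n-1-j}$, surgered along the belt sphere of the slab. The belt sphere is an equator of $\mathrm{pt}\times S^{n-1-j}$ with the standard framing. So the surgery is a connected sum with $S^{j+1}\times S^{n-1-j}$, and $\Phi(\mu\mu^\dagger)=s_{j+1}\id$. By Lemma \ref{lem:sj}, the product of $E(T_j)$ has a bimodule section. Hence $E(T_j)$ is separable, and so semisimple.
\end{proof}

\subsection{Induction over Handles}

\begin{proposition}\label{prop:induction}
If $\partial P$ is connected, then $E(P)$ is semisimple.
\end{proposition}

\begin{proof}
Choose a handle decomposition of $P$, ordered by index, with one $0$-handle and no $(n-1)$-handles. We use induction on the number of handles of index at least $2$. If there are none, then $P$ is a boundary connected sum of copies of $T_1$. A tensor product of semisimple superalgebras over $\C$ is semisimple, so Lemmas \ref{lem:E} and \ref{lem:Tj} settle this case.

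Otherwise write $P=P_1\cup h$, where the last handle $h$ has index $2\leq j\leq n-2$. We may assume that $b$ misses $h$. The belt sphere of $h$ has codimension $j\geq2$ in $\partial P$, so $\partial P_1$ is connected. By induction, $E(P_1)$ is semisimple. Let $i:E(P_1)\to E(P)$ be induced by the inclusion.

\emph{Step 1: a handle slide.} We have $P\bs T_j=P_1\cup h\cup h'$, where $h'$ is a trivially attached $j$-handle. Slide $h$ once over $h'$, away from the base disk and from a disk spanning the attaching sphere of $h'$. Call the new handle $\tilde h$. Its framed attaching sphere is isotopic in $\partial P_1$ to that of $h$, so $P_1\cup\tilde h\cong P$. Moreover $h'$ is trivially attached to $P_1\cup\tilde h$. Since $\partial P$ is connected, $h'$ can be moved back to its original position. We obtain a based diffeomorphism $\sigma$ of $P\bs T_j$ that takes $P$ to $P_1\cup\tilde h$.

We also write $\sigma$ for the induced algebra automorphism of $E(P)\otimes E(T_j)$. Define
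\[
\pi:E(P)\to E(P),\qquad\pi(a)=(\id\otimes\eps_{T_j})\,\sigma(a\otimes1).
\]
By Lemma \ref{lem:E}, $\sigma$ preserves $\eps_P\otimes\eps_{T_j}$. Therefore
\begin{equation}\label{eq:pi}
\eps_P(\pi(a))=s_j\,\eps_P(a).
\end{equation}

\emph{Step 2: the map $\pi$ factors through $i$.} Capping off the summand $T_j\times I$ shows that $\pi$ is given by the complement of an embedding
\[
(P_1\cup\tilde h)\times I\longrightarrow(P\times I)\#(S^j\times S^{n-j}).
\]
In the target, let $C$ be the cocore of $h\times I$, an $(n-j)$-disk. Let $S$ be the double of the cocore of $h'\times I$, an $(n-j)$-sphere with trivial normal bundle. They are disjoint. Each meets the embedded manifold in a single disk, transverse to the core of $\tilde h\times I$.

Remove these two disks, and tube $C$ to $S$ along an arc in that core. This is the Norman trick. The result is a disk $C'$ in the complement, disjoint from the base tube, with the same framed boundary as $C$. A neighborhood of the union of $C'$ with the outgoing boundary $\Db P$ is the trace of the handle $h\times I$. This trace is the bordism that defines $i$. The rest of the complement is connected, because $C'$ has codimension $j\geq2$, and so it is a morphism $\Db P\to\Db P_1$ in $\B_n$. Hence the image of $\pi$ lies in the image of $i$.

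\emph{Step 3: the radical.} Let $J$ be the radical of $E(P)$. Since $E(T_j)$ is semisimple, the radical of $E(P)\otimes E(T_j)$ is $J\otimes E(T_j)$. The automorphism $\sigma$ preserves it, so $\pi(J)\subset J$. By Step 2,
\[
\pi(J)\subset J\cap i(E(P_1)).
\]
The right side is a nilpotent ideal of a semisimple algebra, so it is zero. Now \eqref{eq:pi} and Lemma \ref{lem:sj} show that $\eps_P$ vanishes on the ideal $J$. By Lemma \ref{lem:E}(3), $J=0$.
\end{proof}

\begin{proposition}\label{prop:circle}
For every closed connected $(n-2)$-manifold $K$, the algebra $\Z(S^1\times K)$ is semisimple.
\end{proposition}

\begin{proof}
Let $P_0=I\times K$. The commutative Frobenius algebra $\Z(S^1\times K)$ is $\Z(\Db P_0)$, and its trace is $\Z(S^n)\cdot\eps_{P_0}\circ\kappa$. It suffices to show that this trace vanishes on nilpotent elements, since these form an ideal.

Join the two boundary components of $P_0$ by a $1$-handle, and call the result $P$. Let $a_0\in\Z(\Db P_0)$ be nilpotent, and let $a\in E(P)$ be its image. Then $a$ is nilpotent and lies in the image of $\kappa$. The $1$-handle changes $\Db(P_0\times I)$ by a connected sum with $S^1\times S^{n-1}$, so
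\[
\eps_P(a)=s_1\,\eps_{P_0}(\kappa(a_0)).
\]

By Proposition \ref{prop:induction}, $E(P)$ is semisimple. So the ordinary trace $\tr$ of its regular representation is nondegenerate, and $\eps_P=\tr(u\,\cdot)$ for some $u\in E(P)$. Lemma \ref{lem:E}(4) says that $ua=au$. Hence $ua$ is nilpotent, and $\eps_P(a)=0$. Since $s_1\neq0$, the trace of $a_0$ is zero.
\end{proof}

\begin{theorem}\label{thm:ord}
Every TQFT of dimension $n\geq4$, in the smooth or the topological category, is ordinary.
\end{theorem}

\begin{proof}
Consider the smooth category first. Let $q=2$. If $K$ is connected, Theorem \ref{thm:sphere} writes $\Z(S^1\times K)$ as a product of the corresponding algebras of simple theories. These are semisimple by Proposition \ref{prop:circle}. For general $K$, the algebra is a tensor product over the components of $K$.

Let $q\geq3$. There are embeddings $D^{q-1}\to I\times S^{q-2}\to D^{q-1}$ whose composite is isotopic to the identity. Multiplying by $I\times K$ and taking complements gives algebra homomorphisms
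\[
\Z(S^{q-1}\times K)\to\Z(S^1\times S^{q-2}\times K)\to\Z(S^{q-1}\times K)
\]
whose composite is the identity. The middle algebra is commutative and semisimple by the case $q=2$. So are its subalgebras.

For $q=1$, the algebra $\Z(S^0\times K)$ is the matrix algebra $\End(\Z(K))$.

Now let $\Z$ be defined on topological bordisms. It restricts to a smooth theory with the same sphere algebra and the same numbers $s_j$. So Theorem \ref{thm:sphere} and Lemma \ref{lem:sj} hold for $\Z$. Sections \ref{sec:growth} and \ref{sec:fiber}, and the rest of this section, apply with locally flat embeddings and isotopies, provided that the manifold $P$ of Proposition \ref{prop:circle} has a handle decomposition. If $n\leq5$, then $K$ has dimension at most $3$, so $P$ is smoothable. If $n\geq6$, then $P$ has dimension at least $5$, and handle decompositions exist by \cite[Essay III]{ks} and \cite[Section 9.1]{fq}.
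\end{proof}

\section{Manifolds That No TQFT Distinguishes}\label{sec:cons}

\begin{theorem}\label{thm:stable}
Let $n\geq4$, and let $M$ and $N$ be connected $n$-dimensional bordisms with the same source and target. Suppose that $M\#L\cong N\#L$ relative to the boundary, where $L$ is a connected sum of manifolds $S^j\times S^{n-j}$ with $1\leq j\leq n-1$. Then $\Z(M)=\Z(N)$ for every TQFT $\Z$. This holds in both the smooth and the topological category.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:sphere}, we may assume that $\Z$ is simple. Then $f(L)\Z(M)=f(L)\Z(N)$, and $f(L)\neq0$ by Lemma \ref{lem:sj}.
\end{proof}

\begin{corollary}\label{cor:pairs}
In each of the following cases, no TQFT distinguishes the two closed connected manifolds.
\begin{enumerate}
\item They have dimension at least $5$, and there is an oriented $h$-cobordism between them.
\item They have dimension $4$, and there is an orientation-preserving homeomorphism between them.
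\item They form one of the pairs of \cite[Theorem A]{novey}.
\end{enumerate}
In particular, in every dimension $\geq6$ there are simply connected closed manifolds that are not homotopy equivalent and on which all TQFTs agree.
\end{corollary}

\begin{proof}
In case (1), the manifolds become diffeomorphic after connected sum with the same number of copies of a product of spheres, by the theorem of Hatcher and Lawson \cite{hl}. In case (2), the same holds with $S^2\times S^2$, by Gompf's theorem \cite{gompf}. So Theorem \ref{thm:stable} applies. In case (3), Novey proves that ordinary TQFTs agree on the two manifolds, and Theorem \ref{thm:ord} says that there are no others.
\end{proof}

Theorem \ref{thm:ord} also constrains the representations that a TQFT can produce.

\begin{corollary}
For every TQFT of dimension $n\geq4$, the action of $\SL_{n-1}(\mathbb Z)$ on $\Z(T^{n-1})$ factors through $\SL_{n-1}(\mathbb Z/N)$ for some $N\geq1$.
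\end{corollary}

\begin{proof}
As in the proof of Proposition \ref{prop:lens}, an elementary matrix $e$ acts as multiplication by an element of the algebra $\Z(S^1\times T^{n-2})$, and its eigenvalues are roots of unity. This algebra is commutative and semisimple, so $e^N$ acts trivially for some $N\geq1$. Since $n-1\geq3$, the normal closure of $e^N$ is the congruence subgroup of level $N$ \cite{mennicke}.
\end{proof}

\end{document}
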